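\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Absence of localization for the kicked harmonic oscillator]
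{On the absence of localization for the quantum kicked harmonic oscillator with a generic period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every nonzero kick strength, the Floquet operator of the quantum kicked harmonic oscillator has purely continuous spectrum for a dense $G_\delta$ set of periods. Thus, however weak the kicks, localization fails for a dense set of irrational frequency ratios. The proof uses no information on resonant periods. It rests on a theorem about families $We^{i\tau A}$, with $W$ unitary and $A$ bounded below with compact resolvent: if eigenvalues exist for a non-meager set of $\tau$, then some eigenvector is analytic in $\tau$ and decays exponentially in energy. We obtain the same spectral conclusion for the kicked rotor with any non-trivial kick and any quasi-momentum.
\end{abstract}

\maketitle
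\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The subject of this paper is the periodically kicked Schr\"odinger equation
\begin{equation}\label{eq}
i\partial_t\psi=H\psi+V(x)\sum_{n\in\Z}\delta(t-n\tau)\,\psi,\qquad H=-\partial_x^2+x^2,\quad x\in\R,
\end{equation}
where $V$ is a real function and $\tau$ is the period. The evolution over one period is, by definition, the Floquet operator
\begin{equation}\label{floquet}
\cF_\tau=e^{-iV}e^{-i\tau H}\qquad\text{on }L^2(\R).
\end{equation}
The free classical motion has period $\pi$, so the ratio of the two frequencies is $\tau/\pi$. The choice
\begin{equation}\label{cos}
V(x)=K\cos(\eta x+\theta),\qquad K\ne0,\quad\eta\ne0,
\end{equation}
is the \emph{quantum kicked harmonic oscillator}. It quantizes Zaslavsky's web map \cite{BRZ} and describes a trapped ion in a pulsed standing wave \cite{GCZ}. Planck's constant has been absorbed into $K$ and $\eta$.

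The basic question about this model, studied since \cite{BRZ,SS}, is whether it is localized, that is, whether $\cF_\tau$ has point spectrum. If $\tau/\pi=p/q$ with $q\in\{1,2,3,4,6\}$, then $\cF_\tau^q$ commutes with phase space translations, and this produces extended states \cite{BR}. No other ratio has this symmetry, see \cite[Appendix D]{GJDCZ}. For irrational ratios, Frasca \cite{Fr} predicted localization by comparison with a tight-binding model, and this picture is still in use \cite{VMSLM}. Simulations support it for weak kicks \cite{BR} and suggest that it fails for strong ones \cite{KTH}. As far as we know, neither the presence nor the absence of eigenvalues had been proved for any irrational ratio and any $K\ne0$.

More is known for the kicked rotor. Localization for typical parameters was proved by Bourgain \cite{Bo} at small coupling, and is obtained at all couplings in a recent preprint of Shi and Wen \cite{SW}. In the opposite direction, Casati and Guarneri \cite{CG} showed in 1984 that, for a generic potential, there is continuous spectrum at some non-resonant periods. In the form given by De Bi\`evre and Forni \cite[Theorem 3.1]{DF}, their theorem says that the spectrum is purely continuous for generic periods, provided it is absolutely continuous at the resonant ones. Guarneri \cite{Gu} verified the latter property at the primitive resonances of the cosine rotor.

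This argument, like the general results of Simon \cite{Si}, needs a dense set of parameters at which eigenvalues are already known to be absent. For \eqref{eq}, the periods with translation symmetry form a discrete set, so the argument does not apply. We prove the analogue of the Casati--Guarneri theorem for the oscillator by a different method.

\subsection{Main theorems and related results}

We let $\tau$ range over $\R$. A property holds for \emph{generic} $\tau$ if it holds on a dense $G_\delta$ subset of $\R$.

\begin{theorem}\label{main}
Let $V:\R\to\R$ be the restriction of an entire function. Then $\cF_\tau$ has purely continuous spectrum for generic $\tau$ if and only if $V$ is not a polynomial of degree at most two.

In particular, for the potential \eqref{cos}, with any $K\neq0$, $\eta\ne0$ and $\theta$, there is a dense $G_\delta$ set of periods $\tau$ for which $\tau/\pi$ is irrational and $\cF_\tau$ has no eigenvalue.
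\end{theorem}

\begin{corollary}\label{growth}
Let $V$ be given by \eqref{cos}. For generic $\tau$, every nonzero $\psi\in L^2(\R)$ satisfies
\[
\lim_{N\to\infty}\frac1N\sum_{n=0}^{N-1}\|H^{s/2}\cF_\tau^n\psi\|^2=+\infty\qquad\text{for all }s>0.
\]
\end{corollary}

The next result needs no regularity of $V$ and holds in any dimension.

\begin{theorem}\label{general}
Let $H=-\Delta+\sum_{j=1}^d\nu_j^2x_j^2$ on $L^2(\R^d)$, with all $\nu_j>0$, and let $V:\R^d\to\R$ be measurable. Then $e^{-iV}e^{-i\tau H}$ has purely continuous spectrum for generic $\tau$, unless $e^{-iV}$ agrees almost everywhere with a quotient of two entire functions of order at most two.
\end{theorem}

For $d=1$, this covers every continuous $V$ that is not real analytic. On the circle $\T=\R/2\pi\Z$ we can remove all exceptions but the trivial one. This extends the spectral statement of \cite{CG,DF} to all potentials and all quasi-momenta.

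\begin{theorem}\label{rotor}
Let $\beta\in\R$, and let $V:\T\to\R$ be measurable, with $e^{-iV}$ not almost everywhere constant. Then $e^{-iV}e^{-i\tau(-i\partial_x+\beta)^2}$ has purely continuous spectrum on $L^2(\T)$ for generic $\tau$.
\end{theorem}

The phenomenon also occurs without $\delta$-kicks, for a bounded potential that is switched on during half of each period.

\begin{theorem}\label{square}
Let $H=-\partial_x^2+x^2$ and let $V\in L^\infty(\R)$ be real. Assume that, near some point $x_0$, $V$ agrees on the left and on the right of $x_0$ with smooth functions $V_-$ and $V_+$ such that $V_-(x_0)\ne V_+(x_0)$. Then $e^{-i\tau(H+V)/2}e^{-i\tau H/2}$ has purely continuous spectrum for generic $\tau$.
\end{theorem}

For comparison, KAM theory gives pure point spectrum on a Cantor set of frequencies of large measure when the potential is small, decays in space and is analytic in time \cite{Wa,GT}.

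\begin{remark}
A dense $G_\delta$ set may have measure zero. Theorem \ref{main} shows that irrationality of $\tau/\pi$ is never sufficient for localization, and that eigenvalues persist on no interval of periods. It does not decide whether weak kicks localize for almost every $\tau$. Nor does it decide whether the continuous spectrum is singular.
\end{remark}

\subsection{New ingredients and outline}

Gordon \cite{Go} and del Rio, Makarov and Simon \cite{DMS} proved that rank one perturbations destroy embedded eigenvalues for generic coupling constants, and Gordon \cite{Go2} treated finite rank. As in those works, Baire's theorem reduces our problem to an eigenvalue that persists over a whole interval of parameters. One expects such an eigenvalue to be destroyed by avoided crossings with high energy states, as argued for driven systems by Hone, Ketzmerick and Kohn \cite{HKK}. However, the parameter $\tau$ multiplies an unbounded operator of infinite rank, and we know nothing about the high energy states.

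We therefore make the period complex. In a half-plane of periods the Floquet operator is a compact contraction. The proof then has two ingredients.

(I) \emph{Automatic analyticity.} A persistent eigenvalue, which at first is only continuous in $\tau$, has on some subinterval an analytic eigenvector that decays exponentially in energy (Theorem \ref{abstract}). This is in the spirit of Loewner's theorem \cite{Lo}, where positivity also forces analytic continuation. The eigenvectors are not assumed to have finite energy, and the eigenvalue may have any multiplicity.

(II) \emph{Rigidity.} For the oscillator, vectors that decay exponentially in energy are entire functions of order at most two. Multiplication by $e^{-iK\cos\eta x}$, which has infinite order, cannot map one nonzero such function to another.

Section 2 states the analyticity theorem and deduces the results above. Section 3 proves it. Appendix A contains a lemma needed only for the rotor, and Appendix B collects auxiliary facts.

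\subsection{Notation}

Scalar products are linear in the first argument. We write $\CC_+$ for the open upper half-plane, and
\[
\omega_z(d\sigma)=\frac{\im z}{\pi|\sigma-z|^2}\,d\sigma
\]
for the harmonic measure of $\CC_+$ at $z$. We say that $z\to\tau\in\R$ nontangentially if $|z-\tau|/\im z$ stays bounded. Eigenvalues of compact operators are counted with algebraic multiplicity. For a self-adjoint operator $A$ that is bounded below,
\[
\cA(A)=\bigcup_{c>0}D(e^{cA})
\]
is its space of analytic vectors.

\section{Analyticity theorem and its applications}

\subsection{Analyticity theorem}

Let $A$ be a self-adjoint operator on a Hilbert space $\cH$, bounded below and with compact resolvent. Let $W$ be any unitary operator on $\cH$, and put
\[
U(z)=We^{izA},\qquad \im z\ge0 .
\]

\begin{theorem}\label{abstract}
One of the following holds.

(a) For generic $\tau\in\R$, the operator $U(\tau)$ has no eigenvalue.

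(b) There are an open disc $B$ with real center and holomorphic maps $\mu:B\to\CC\setminus\{0\}$ and $\phi:B\to\cH\setminus\{0\}$ such that
\[
\phi(z)\in\cA(A),\qquad U(z)\phi(z)=\mu(z)\phi(z)\qquad(z\in B,\ \im z\ge0).
\]
\end{theorem}

\begin{corollary}\label{criterion}
If $f=0$ is the only vector with $f\in\cA(A)$ and $Wf\in\cA(A)$, then $U(\tau)$ has no eigenvalue for generic $\tau$.
\end{corollary}

\begin{proof}
In case (b), take a real $\tau\in B$ and $f=e^{i\tau A}\phi(\tau)\neq0$. Both $f$ and $Wf=\mu(\tau)\phi(\tau)$ belong to $\cA(A)$.
\end{proof}

\subsection{Application to the kicked harmonic oscillator}

\begin{proof}[Proof of Theorem \ref{general}]
Take $A=H$ and $W=e^{-iV}$, so that the Floquet operator is $U(-\tau)$. Suppose that its spectrum is not purely continuous for generic $\tau$. Corollary \ref{criterion} gives nonzero $f,g\in\cA(H)$ with $e^{-iV}f=g$. By Lemma \ref{mehler}, $f$ and $g$ are entire of order at most two. In particular $f\ne0$ almost everywhere on $\R^d$, and $e^{-iV}=g/f$.
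\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $V$ be entire, and suppose that $e^{-iV}f=g$ on $\R$ with $f,g$ nonzero entire functions of order at most two. The identity extends to $\CC$, so $f$ and $g$ have the same zeros. By Hadamard's factorization theorem, $g/f$ is the exponential of a polynomial of degree at most two. Hence $V$ is a polynomial of degree at most two. With Theorem \ref{general}, this proves sufficiency. Removing the countable set $\pi\mathbb Q$ from a dense $G_\delta$ leaves a dense $G_\delta$.

Conversely, let $V=\kappa x^2+\kappa'x+\kappa''$. Then $\cF_\tau$ quantizes an affine symplectic map whose linear part has trace $2\cos2\tau-2\kappa\sin2\tau$. On some interval of periods this trace lies in $(-2,2)$, and the map is symplectically conjugate to a rotation. A phase space translation and a metaplectic operator then conjugate $\cF_\tau$ to $e^{i\alpha}e^{-i\sigma H}$ for some real $\alpha,\sigma$. This operator has pure point spectrum.
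\end{proof}

\begin{proof}[Proof of Corollary \ref{growth}]
The projection $\one_{H\le L}$ has finite rank. If $\cF_\tau$ has no eigenvalue, Wiener's theorem gives $N^{-1}\sum_{n<N}\|\one_{H\le L}\cF_\tau^n\psi\|^2\to0$. The lower limit of the averages in the statement is therefore at least $L^s\|\psi\|^2$, for every $L$.
\end{proof}

\subsection{Proof of Theorems \ref{rotor} and \ref{square}}

The following lemma is proved in Appendix \ref{appA}.

\begin{lemma}\label{trig}
Let $A=(-i\partial_x+\beta)^2$ on $L^2(\T)$, $0\ne\phi\in\cA(A)$ and $z\in\CC_+$. If $|e^{izA}\phi|=c|\phi|$ on $\T$ for some constant $c>0$, then $\phi$ is a trigonometric polynomial.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{rotor}]
Take $A$ as in the lemma, with eigenvalues $\alpha_n=(n+\beta)^2$, and $W=e^{-iV}$. Suppose that case (b) of Theorem \ref{abstract} holds. By Lemma \ref{trig}, $\phi(z)$ is a trigonometric polynomial for each $z\in B\cap\CC_+$.

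Let $S$ be the set of $n$ for which the Fourier coefficient $\phi_n(z)$ is not identically zero. For all but countably many $z$, these coefficients are all nonzero. Hence $S$ is finite. Put $n_-=\min S$ and $n_+=\max S$. For such $z\in B\cap\CC_+$, the formula $W=\mu(z)\phi(z)/(e^{izA}\phi(z))$ shows that $W$ is a rational function of $w=e^{ix}$, with
\[
W(0)=\mu(z)e^{-iz\alpha_{n_-}},\qquad W(\infty)=\mu(z)e^{-iz\alpha_{n_+}}.
\]
Since $W$ does not depend on $z$, we get $\alpha_{n_-}=\alpha_{n_+}=:\alpha$ and $\mu(z)=W(0)e^{iz\alpha}$. Also $|W(0)|=1$, because $|\mu|=1$ on the real axis.

Taking norms in the eigenvalue equation gives $\|e^{-yA}\phi(z)\|=e^{-y\alpha}\|\phi(z)\|$, where $y=\im z>0$. By convexity, $\alpha_n\le\alpha$ for $n\in S$, so $A\phi(z)=\alpha\phi(z)$. Thus $W$ is constant, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{square}]
On $L^2(\R)\oplus L^2(\R)$, take $A=\frac12\big(H\oplus(H+V)\big)$ and $W(f_1,f_2)=(f_2,f_1)$. Then $U(-\tau)^2$ is block diagonal, and its first block is the operator in the statement. If $U(-\tau)$ has no eigenvalue, neither does its square. By Corollary \ref{criterion}, it suffices to show that every $f\in\cA(H)\cap\cA(H+V)$ vanishes.

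Such an $f$ is entire by Lemma \ref{mehler}. For each $k\ge1$, the function $(H+V)^kf$ lies in $D(H)$, so it is $C^1$. On the two sides of $x_0$ it agrees with $(H+V_\pm)^kf$. Hence $L_kf$ and $(L_kf)'$ vanish at $x_0$, where
\[
L_k=(H+V_+)^k-(H+V_-)^k=(-1)^{k-1}k\,(V_+-V_-)\,\partial_x^{2k-2}+\text{lower order terms}.
\]
By induction on $k$, all derivatives of $f$ vanish at $x_0$. Therefore $f=0$.
\end{proof}

\section{Proof of the analyticity theorem via complex periods}

Adding a constant to $A$ multiplies $U(z)$ by a scalar exponential, so we assume $A\ge1$. Then $U(z)$ and $U(z)^*$ are strongly continuous on $\overline{\CC_+}$. On $\CC_+$, the operator $U(z)$ is compact and holomorphic in norm, and $\|U(z)\|<1$. We write
\[
\cQ=D(A^{1/2}),\qquad q(u,w)=\langle A^{1/2}u,A^{1/2}w\rangle,\qquad q(u)=q(u,u).
\]
Bounded subsets of $\cQ$ are precompact in $\cH$. For $u\in\cH$ and $n\ge0$, the Poisson formula gives
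\begin{equation}\label{poisson}
\langle U(z)^nu,u\rangle=\int_\R\langle U(\sigma)^nu,u\rangle\,\omega_z(d\sigma),\qquad z\in\CC_+.
\end{equation}

Throughout this section we assume that alternative (a) fails. We first find a continuous curve of eigenvalues and show that its argument is monotone. Above almost every point of the curve, we then find eigenvalues of $U(z)$ for $z$ in a small cone. The main step extends these eigenvalues across the gaps between the cones. Reflection in the real axis completes the proof.

\subsection{A monotone curve of eigenvalues}

Fix $\varepsilon=1/100$. For a unit vector $e$, let $F_e$ be the set of real $\tau$ such that $U(\tau)$ has an eigenvector $u$ with $\|u-e\|\le\varepsilon$. This set is closed. Indeed, if $\tau_n\to\tau$, we may assume that the eigenvalues converge and that the eigenvectors converge weakly, and the eigenvalue equation passes to the limit because $U(\tau_n)^*\to U(\tau)^*$ strongly.

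The set of $\tau$ for which $U(\tau)$ has an eigenvalue is the union of the $F_e$ over a countable dense set of unit vectors. Since (a) fails, Baire's theorem shows that some $F_e$ contains a compact interval $I$ of positive length. We fix this $e$.

Two vectors within distance $1/2$ of $e$ are not orthogonal. So the eigenvalue $\lambda(\tau)$ in the definition of $F_e$ is unique. Its graph is closed by the argument above, so it is continuous on $I$. Write $\lambda=e^{iE}$ with $E:I\to\R$ continuous. Let $P_\tau$ be the orthogonal projection onto $\ker(U(\tau)-\lambda(\tau))$, and put $S_n(z)=\langle U(z)^ne,e\rangle$. Then
\begin{equation}\label{Sn}
\|e-P_\tau e\|\le\varepsilon,\qquad|S_n(\tau)-\lambda(\tau)^n|\le2\varepsilon^2\qquad(\tau\in I,\ n\ge0).
\end{equation}

\begin{lemma}\label{monotone}
The function $E$ is nondecreasing.
\end{lemma}

\begin{proof}
By \eqref{Sn}, on $I$ we have $1/2\le|S_n|\le1$, and $S_n$ has a continuous argument $\theta_n$ with $|\theta_n-nE|\le1$. This argument extends continuously to a thin rectangle above $I$, depending on $n$, in which $S_n\ne0$.

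Let $p_n$ be the Poisson integral of $\one_I\log|S_n|$. Since $S_n$ is holomorphic and $|S_n|\le1$, we have $\log|S_n|-p_n\le0$ in $\CC_+$. This difference is harmonic in the rectangle and vanishes continuously on the interior of $I$. By reflection it is smooth up to the interior of $I$, and its vertical derivative there is nonpositive.

Let $\chi\ge0$ be smooth and supported in the interior of $I$, with Poisson integral $\widetilde\chi$. For small $y>0$, the Cauchy--Riemann equations give
\begin{align*}
-\int\chi'(\tau)\,\theta_n(\tau+iy)\,d\tau={}&-\int\chi(\tau)\,\partial_y(\log|S_n|-p_n)(\tau+iy)\,d\tau\\
&-\int_I\log|S_n(\tau)|\,\partial_y\widetilde\chi(\tau+iy)\,d\tau .
\end{align*}
As $y\to0$, the first term on the right has a nonnegative limit. The second is bounded independently of $n$ and $y$, because $\partial_y\widetilde\chi$ is bounded. It follows that $-n\int\chi'E\ge-C_\chi$ for all $n$. Hence $E'\ge0$ in the sense of distributions.
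\end{proof}

\subsection{Regular points}

Let $\cE_\tau=\cQ\cap\ker(U(\tau)-\lambda(\tau))$. We call an interior point $\tau$ of $I$ \emph{regular} if $E$ is differentiable at $\tau$ and
\begin{equation}\label{FH}
q(u)=E'(\tau)\|u\|^2\qquad\text{for all }u\in\cE_\tau .
\end{equation}
At a regular point the unit ball of $\cE_\tau$ is precompact, so $m(\tau)=\dim\cE_\tau$ is finite. We denote by $\Pi_\tau$ the orthogonal projection onto $\cE_\tau$.

\begin{lemma}\label{regular}
Almost every $\tau\in I$ is regular. At every regular point, $\|e-\Pi_\tau e\|\le3\varepsilon$, and so $m(\tau)\ge1$.
\end{lemma}

\begin{proof}
By Lemma \ref{monotone}, $E$ is differentiable almost everywhere. Suppose that \eqref{FH} fails at uncountably many points of differentiability. At each of them choose a unit vector $u_\tau\in\cE_\tau$ with $q(u_\tau)\ne E'(\tau)$. Since $\R\times\cQ$ is separable, one of the pairs $(\tau,u_\tau)$ is the limit in this space of other such pairs $(\tau_n,u_n)$. Put $h_n=\tau_n-\tau\neq0$. Computing $\langle U(\tau_n)u_n,U(\tau)u_\tau\rangle$ in two ways, we get
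\[
\Big\langle\frac{e^{ih_nA}-1}{ih_n}u_n,u_\tau\Big\rangle=\frac{e^{i(E(\tau_n)-E(\tau))}-1}{ih_n}\,\langle u_n,u_\tau\rangle .
\]
Since $|e^{iht}-1|\le|h|t$ for real $h$ and $t\ge0$, we may pass to the limit. This gives $q(u_\tau)=E'(\tau)$, a contradiction.

Now let $\tau$ be regular. Choose $\vartheta>0$ so small that
\[
\int_\R\min\{2,\vartheta E'(\tau)|\xi|\}\,\frac{d\xi}{\pi(1+\xi^2)}\le\varepsilon^2 .
\]
Put
\[
z_n=\tau+\frac{i\vartheta}n,\qquad T_n=\overline{\lambda(\tau)}\,U(z_n),\qquad w_n=\frac1n\sum_{k=0}^{n-1}T_n^ke .
\]
For $k\le n$ and $\sigma\in I$, \eqref{Sn} gives
\[
\big|\overline{\lambda(\tau)}^{\,k}S_k(\sigma)-1\big|\le2\varepsilon^2+n|E(\sigma)-E(\tau)| .
\]
The left side is at most $2$ for every real $\sigma$. Substitute $\sigma=\tau+\vartheta\xi/n$ in \eqref{poisson}. By dominated convergence,
\[
\limsup_{n\to\infty}\,\max_{k\le n}|\langle T_n^ke,e\rangle-1|\le3\varepsilon^2 .
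\]
As $\|w_n\|\le1$, it follows that $\limsup\|w_n-e\|^2\le6\varepsilon^2$.

On the other hand, $\|T_nw_n-w_n\|\le2/n$. Hence
\[
\|w_n\|^2-\|U(z_n)w_n\|^2\le\frac4n=\frac4\vartheta\im z_n .
\]
By Lemma \ref{compact}, a subsequence of $(w_n)$ converges in norm to some $w\in\cQ$. Then $w\in\cE_\tau$ and $\|w-e\|\le3\varepsilon$.
\end{proof}

The eigenvalue $\lambda(\tau)$ may be embedded in the rest of the spectrum of $U(\tau)$. Nevertheless, first order perturbation theory is valid in nontangential directions.

\begin{lemma}\label{firstorder}
Let $\tau$ be regular and let $z\to\tau$ nontangentially. Then eventually $U(z)$ has a group of $m(\tau)$ eigenvalues of the form
\[
\lambda(\tau)+\lambda'(\tau)(z-\tau)+o(|z-\tau|),
\]
and the Riesz projection of this group tends to $\Pi_\tau$ in norm.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda(\tau)$, $E'=E'(\tau)$ and $h=z-\tau$. We claim that
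\begin{equation}\label{resolvent}
i\lambda h\,\big(\lambda(1+ih\xi)-U(z)\big)^{-1}\longrightarrow\frac{\Pi_\tau}{\xi-E'}
\end{equation}
in norm, locally uniformly in $\xi\in\CC\setminus\{E'\}$. The lemma follows by integrating over arbitrarily small circles around $E'$.

Let $z_n=\tau+h_n\to\tau$ nontangentially and $\xi_n\to\xi\ne E'$. Suppose that $(u_n)$ is bounded, that $g_n\to g$ weakly, and that
\begin{equation}\label{ug}
\big(\lambda(1+ih_n\xi_n)-U(z_n)\big)u_n=i\lambda h_ng_n .
\end{equation}
Then $\|U(z_n)u_n\|\ge\|u_n\|-O(\im z_n)$. By Lemma \ref{compact}, along a subsequence $u_n\to u\in\cQ$ in norm, and \eqref{ug} shows that $u\in\cE_\tau$. For $w\in\cE_\tau$ we have $\langle U(z_n)u_n,w\rangle=\lambda\langle e^{ih_nA}u_n,w\rangle$. Lemma \ref{compact} and the polarized form of \eqref{FH} now give
\[
\langle g_n,w\rangle=\xi_n\langle u_n,w\rangle-\Big\langle\frac{e^{ih_nA}-1}{ih_n}u_n,w\Big\rangle\longrightarrow(\xi-E')\langle u,w\rangle .
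\]
Thus $u=\Pi_\tau g/(\xi-E')$.

In particular, we cannot have $\|u_n\|=1$ and $\|g_n\|\to0$. Hence, for small $h$, the operator on the left of \eqref{ug} is bounded below by a constant times $|h|$, locally uniformly in $\xi\neq E'$. It is invertible by the Fredholm alternative.

Finally, take any unit vectors $g_n$ and define $u_n$ by \eqref{ug}. Along a subsequence $g_n\to g$ weakly, and then $\Pi_\tau g_n\to\Pi_\tau g$ in norm. By the above, $\|u_n-\Pi_\tau g_n/(\xi_n-E')\|\to0$ along a further subsequence. This proves \eqref{resolvent}.
\end{proof}

\subsection{Isolation and comparison of complex eigenvalues}

Choose a regular point $\tau_0$ at which $m(\tau)$ is minimal, and put $m=m(\tau_0)$. Multiplying $W$ by a constant phase, we assume that $\lambda(\tau_0)=1$ and $E(\tau_0)=0$. We shrink $I$ around $\tau_0$ so that $|E|\le1$ on $I$. The map
\[
\gamma(\mu)=i\,\frac{1-\mu}{1+\mu},\qquad\im\gamma(\mu)=\frac{1-|\mu|^2}{|1+\mu|^2},
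\]
sends the unit disc onto $\CC_+$. The function $G=\gamma\circ\lambda=\tan(E/2)$ is continuous and nondecreasing on $I$. Set
\[
s=G'(\tau_0)+1,\qquad M=6s .
\]

An orthonormal family that is bounded in $\cQ$ is finite. So we can fix $\delta\in(0,1/2)$ such that no eigenvalue $\mu$ of $U(\tau_0)$ with $0<|\mu-1|\le\delta$ has a unit eigenvector $u\in\cQ$ with $q(u)\le4M$. For $z\in\CC_+$, let
\[
\Lambda(z)=\{\mu\in\CC:\ |\mu-1|\le\delta,\ \ \im\gamma(\mu)\le2M\im z\}.
\]
Let $R(z)$ be the Riesz projection of $U(z)$ for its finitely many eigenvalues in $\Lambda(z)$.

\begin{lemma}\label{isolation}
There is $r>0$ with the following property. If $z\in\CC_+$, $|z-\tau_0|<r$ and $\rank R(z)\ge m$, then
\[
\rank R(z)=m,\qquad\|R(z)-\Pi_{\tau_0}\|\le\varepsilon,
\]
and the eigenvalues of $U(z)$ in $\Lambda(z)$ satisfy $|\mu-1|<\delta/2$.
\end{lemma}

\begin{proof}
Let $z_n\to\tau_0$ with $\rank R(z_n)\ge m$. It suffices to prove the conclusions along a subsequence. We may assume that $k=\min\{\rank R(z_n),m+1\}$ is constant. Schur triangularization gives orthonormal vectors $u_{1,n},\dots,u_{k,n}$ in the range of $R(z_n)$ such that the numbers $\mu_{j,n}=\langle U(z_n)u_{j,n},u_{j,n}\rangle$ are eigenvalues in $\Lambda(z_n)$. Both
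\[
1-\|U(z_n)u_{j,n}\|^2\qquad\text{and}\qquad\|(U(z_n)-\mu_{j,n})u_{j,n}\|^2
\]
are at most $1-|\mu_{j,n}|^2\le8M\im z_n$.

By Lemma \ref{compact}, along a subsequence the $u_{j,n}$ converge to orthonormal eigenvectors $u_j$ of $U(\tau_0)$ with $q(u_j)\le4M$. By the choice of $\delta$, we have $\mu_{j,n}\to1$ and $u_j\in\cE_{\tau_0}$. Hence $k=m$, and the $u_j$ form a basis of $\cE_{\tau_0}$.

Triangularizing $U(z_n)^*$ on the range of $R(z_n)^*$ gives an orthonormal basis $(w_{j,n})$ of that range. Again the numbers $\langle U(z_n)w_{j,n},w_{j,n}\rangle$ are eigenvalues in $\Lambda(z_n)$. So, along a subsequence, this basis also converges to an orthonormal basis of $\cE_{\tau_0}$. Now $R(z_n)u=\sum_lc_lu_{l,n}$, where the $c_l$ solve
\[
\sum_{l=1}^mc_l\langle u_{l,n},w_{j,n}\rangle=\langle u,w_{j,n}\rangle,\qquad1\le j\le m .
\]
The matrix of this system tends to a unitary matrix. Therefore $R(z_n)\to\Pi_{\tau_0}$ in norm.
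\end{proof}

Let $\cG$ be the set of $z\in\CC_+$ with $|z-\tau_0|<r$ such that $\rank R(z)=m$ and all eigenvalues in $\Lambda(z)$ satisfy $\im\gamma(\mu)<2M\im z$. If $z\in\cG$ is moved slightly, these $m$ eigenvalues stay in the interior of $\Lambda(z)$, and by Lemma \ref{isolation} no others enter $\Lambda(z)$. Hence $\cG$ is open, and the maps
\[
R(z),\qquad\mu(z)=\frac1m\tr\big(U(z)R(z)\big),\qquad N(z)=\big(U(z)-\mu(z)\big)R(z)
\]
are holomorphic on $\cG$.

\begin{lemma}\label{cones}
Let $\tau$ be regular, with $|\tau-\tau_0|<r$, $|\lambda(\tau)-1|<\delta$ and $G'(\tau)<2M$. Let $z\to\tau$ nontangentially. Then eventually $z\in\cG$. Moreover $R(z)\to\Pi_\tau$ and $N(z)\to0$, and every eigenvalue $\mu\in\Lambda(z)$ satisfies
\[
\im\gamma(\mu)=(G'(\tau)+o(1))\im z .
\]
\end{lemma}

\begin{proof}
The eigenvalues of Lemma \ref{firstorder} satisfy $\gamma(\mu)=G(\tau)+G'(\tau)(z-\tau)+o(\im z)$, so they lie in $\Lambda(z)$. Their number is $m(\tau)\ge m$. By Lemma \ref{isolation}, $m(\tau)=m$ and they are all the eigenvalues in $\Lambda(z)$. Thus $R(z)\to\Pi_\tau$ and $N(z)\to(U(\tau)-\lambda(\tau))\Pi_\tau=0$.
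\end{proof}

The next lemma compares complex eigenvalues at two heights, using the monotonicity of the real curve.

\begin{lemma}\label{comparison}
Let $y>0$ and $[\tau-60y,\tau+60y]\subset I$. Put $z_1=\tau+iy$ and $z_2=\tau+20iy$. For $j=1,2$, let $\mu_j$ be an eigenvalue of $U(z_j)$ that has an eigenvector within distance $4\varepsilon$ of $e$. Then
\[
\im\gamma(\mu_2)\ge5\im\gamma(\mu_1).
\]
\end{lemma}

\begin{proof}
Put $\zeta_j=\gamma(\mu_j)\in\CC_+$. We first use spectral averaging. Let $\phi_j$ be the normalized eigenvector, so that $\|\phi_j-e\|\le8\varepsilon$. Let $\varrho_\sigma$ be the spectral measure of $\phi_j$ for the unitary operator $U(\sigma)$. By \eqref{poisson}, the probability measure $\int\varrho_\sigma\,\omega_{z_j}(d\sigma)$ has moments $\mu_j^n$ for $n\ge0$. It is therefore the harmonic measure of the unit disc at $\mu_j$. For $\sigma\in I$,
\[
\varrho_\sigma(\{\lambda(\sigma)\})=\|P_\sigma\phi_j\|^2\ge1-81\varepsilon^2>0.99 .
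\]
By conformal invariance of harmonic measure, every compact interval $J\subset I$ satisfies
\begin{equation}\label{averaging}
\omega_{\zeta_j}(G(J))\ge0.99\,\omega_{z_j}(J).
\end{equation}

Take $J=[\tau-20y,\tau+20y]$, and let $\ell$ be the length of the interval $G(J)$. By \eqref{averaging} with $j=1$,
\[
\frac2\pi\arctan\frac{\ell}{2\im\zeta_1}\ge\omega_{\zeta_1}(G(J))\ge0.99\cdot\frac2\pi\arctan20>0.95 .
\]
Since $\tan(0.475\pi)>12.5$, we obtain $\ell\ge25\im\zeta_1$.

Next let $J_-$ and $J_+$ be the intervals of length $40y$ adjacent to $J$. By \eqref{averaging} with $j=2$,
\[
\omega_{\zeta_2}(G(J_\pm))\ge\frac{0.99}\pi\Big(\arctan3-\frac\pi4\Big)>\frac18 .
\]
As $G$ is monotone, $G(J_-)$ and $G(J_+)$ lie on opposite sides of $G(J)$. So each of the two half-lines complementary to $G(J)$ has $\omega_{\zeta_2}$-measure greater than $1/8$. This forces $\ell\le2\cot(\pi/8)\im\zeta_2<5\im\zeta_2$. The two bounds on $\ell$ give the result.
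\end{proof}

\subsection{Continuation to the real axis}

Take $\rho\in(0,r/3)$ so small that $[\tau_0-3\rho,\tau_0+3\rho]\subset I$, that $|\lambda-1|<\delta$ on this interval, and that $G(\tau_0+\rho)-G(\tau_0)<s\rho$. Since $G$ is monotone, $\int_{\tau_0}^{\tau_0+\rho}G'<s\rho$. Hence the set
\[
T=\{\tau\in(\tau_0,\tau_0+\rho):\ \tau\text{ is regular and }G'(\tau)<s\}
\]
has positive measure.

For $0<Y\le\rho$, consider the truncated cones
\[
\Gamma_\tau=\{z\in\CC_+:\ |\re z-\tau|\le\im z\le Y\}.
\]
Let $T_Y$ be the set of $\tau\in T$ such that $\Gamma_\tau\subset\cG$ and, for every $z\in\Gamma_\tau$, all eigenvalues in $\Lambda(z)$ satisfy $\im\gamma(\mu)\le s\im z$. By Lemma \ref{cones}, the sets $T_Y$ increase to $T$ as $Y\downarrow0$. Fix $Y$ such that $T_Y$ has positive outer measure. Then choose $a<b$ in $T_Y$ such that $20(b-a)\le Y$ and $Z=T_Y\cap[a,b]$ has positive outer measure.

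The set
\[
\Omega=\{z:\ \dist(\re z,Z)<\im z<Y\}
\]
is a Jordan domain with rectifiable boundary, and $\Omega\subset\cG$. By Lemma \ref{cones}, $N$ has nontangential limit zero at every point of $T\cap\overline Z$. This is a subset of $\partial\Omega$ of positive length. Lemma \ref{privalov}, applied to the matrix elements of $N$, shows that $N=0$ on $\Omega$. Thus $N=0$ on the connected component $\cG_0$ of $\cG$ that contains $\Omega$.

Consequently, for $z\in\cG_0$, the only eigenvalue of $U(z)$ in $\Lambda(z)$ is $\mu(z)$, and it has multiplicity $m$. By Lemmas \ref{regular} and \ref{isolation}, the vector $\phi(z)=R(z)e$ satisfies
\begin{equation}\label{phi}
U(z)\phi(z)=\mu(z)\phi(z),\qquad\|\phi(z)-e\|\le4\varepsilon .
\end{equation}
The function $v(z)=\im\gamma(\mu(z))$ is positive and harmonic on $\cG_0$. Moreover,
\begin{equation}\label{sides}
\Gamma_a\cup\Gamma_b\subset\cG_0,\qquad v(z)\le s\im z\quad\text{on }\Gamma_a\cup\Gamma_b .
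\end{equation}

Let $D=\bigcup_{a\le\tau\le b}\Gamma_\tau$. This trapezoid is contained in $\{|z-\tau_0|<r\}$. The part of $D$ outside $\Gamma_a\cup\Gamma_b$ is a triangle with base $(a,b)$ and height $(b-a)/2$.

\begin{lemma}[Continuation]\label{continuation}
We have $D\subset\cG_0$, and $v(z)<M\im z$ on $D$.
\end{lemma}

\begin{proof}
Put $D_t=D\cap\{\im z\ge t\}$. Let $y$ be the infimum of the $t>0$ such that $D_t\subset\cG_0$ and $v<M\im z$ on $D_t$. By \eqref{sides}, $y\le(b-a)/2$. Suppose that $y>0$.

Let $z$ be a point of the bottom edge of $D_y$. Any limit point of $\mu(z+it)$ as $t\downarrow0$ is an eigenvalue of $U(z)$ of multiplicity at least $m$, by norm continuity and compactness of $U$. It satisfies $|\mu-1|\le\delta/2$ and $\im\gamma(\mu)\le My$. By Lemma \ref{isolation}, $z\in\cG$, and hence $z\in\cG_0$. Thus $D_y\subset\cG_0$ and $v\le M\im z$ on $D_y$.

If this inequality were strict everywhere on the compact set $D_y$, we could decrease $y$. So there is $z_1=\tau+iy\in D_y$ with $v(z_1)=My$. By \eqref{sides}, $a<\tau<b$.

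The top and the lateral sides of $D_y$ lie in $\Gamma_a\cup\Gamma_b$. The maximum principle therefore gives
\[
v(z)\le s\im z+My\qquad\text{on }D_y .
\]
Since $y\le Y/40\le\rho/40$, the point $z_2=\tau+20iy$ belongs to $D_y$, and $[\tau-60y,\tau+60y]\subset I$. By \eqref{phi}, Lemma \ref{comparison} applies. We obtain
\[
5My=5v(z_1)\le v(z_2)\le(20s+M)\,y .
\]
This contradicts $M=6s$.
\end{proof}

\subsection{Proof of Theorem \ref{abstract}}

By Lemma \ref{continuation}, the imaginary part of $\gamma\circ\mu$ tends to zero on $(a,b)$. By Schwarz reflection, $\gamma\circ\mu$ extends holomorphically across $(a,b)$, and hence so does $\mu$.

Let $\tau\in(a,b)$. By \eqref{phi}, a weak limit point of $\phi(\tau+iy)$ as $y\downarrow0$ is an eigenvector of $U(\tau)$ within distance $4\varepsilon$ of $e$, with eigenvalue $\mu(\tau)$. It is not orthogonal to $P_\tau e$, so $\mu(\tau)=\lambda(\tau)$. Thus $G$ is analytic on $(a,b)$, and
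\[
G'(\tau)=\lim_{y\downarrow0}\frac{v(\tau+iy)}y\le M .
\]

Lemma \ref{cones} now applies at every regular point of $(a,b)$. It shows that $R(\tau+iy)\to\Pi_\tau=\Pi_\tau^*$ for almost every $\tau\in(a,b)$. Define $R(z)=R(\bar z)^*$ for $\bar z\in D$. Then $R$ is holomorphic on both sides of $(a,b)$ and satisfies $\|R-\Pi_{\tau_0}\|\le\varepsilon$. Its vertical limits from the two sides agree almost everywhere. By dominated convergence and Morera's theorem, $R$ extends holomorphically across $(a,b)$. So does $\phi=Re$, which does not vanish.

It remains to prove the decay. Take a closed disc, with center $\tau_1\in(a,b)$ and radius $2\kappa$, near which $\mu$ and $\phi$ are holomorphic and $\mu\ne0$. Put $f=\mu W^*\phi$, and let $C$ bound $\|\phi\|$ and $\|f\|$ on this disc. For integers $L\ge1$, let $Q_L=\one_{[L,L+1)}(A)$. By \eqref{phi},
\[
Q_Lf(z)=e^{izA}Q_L\phi(z)
\]
in the upper half of the disc. Both sides are holomorphic, so the identity holds in the whole disc. Therefore
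\[
\|Q_L\phi(z)\|\le Ce^{-L|\im z|}\qquad\text{when }\im z<0 .
\]

Let $B=\{|z-\tau_1|<\kappa/4\}$ and $z\in B$. At least one third of the circle with center $z$ and radius $\kappa$ lies below the line $\im\zeta=-\kappa/4$. Since $\log\|Q_L\phi\|$ is subharmonic, we get $\|Q_L\phi(z)\|\le Ce^{-\kappa L/12}$. Hence $\phi(z)\in D(e^{cA})$ for $c<\kappa/12$. Finally, the eigenvalue equation in \eqref{phi} extends to real $z\in B$ by continuity. This is alternative (b). \qed

\appendix

\section{Proof of Lemma \ref{trig}}\label{appA}

Put $f=e^{izA}\phi$ and $y=\im z$. The Fourier coefficients of $\phi$ and $f$ have Gaussian decay. So both are holomorphic functions of $w=e^{ix}\in\CC\setminus\{0\}$, bounded by $\exp(C+C\log^2|w|)$. For $g\in\{f,\phi\}$ and $t\ge0$, set
\[
J_g(t)=\sum_\pm\int_0^{2\pi}\log|g(e^{\pm t+ix})|\,\frac{dx}{2\pi},\qquad
L_g(t)=\frac12\sum_\pm\log\sum_{n\in\Z}|g_n|^2e^{\pm2nt}.
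\]
Then $J_g\le L_g$. The hypothesis extends analytically to the identity $f(w)\overline{f(1/\bar w)}=c^2\phi(w)\overline{\phi(1/\bar w)}$, which gives $J_f=J_\phi+2\log c$.

Let $w_j$ be the zeros of $\phi$, let $t_j=\log|w_j|$, and let $\nu(t)$ be the number of $j$ with $|t_j|\le t$. Jensen's formula reads $J_\phi(t)=J_\phi(0)+\int_0^t\nu$. Hence $\nu(t)=O(t)$ as $t\to\infty$. It follows that
\begin{equation}\label{product}
\phi(w)=c_0w^k\prod_{t_j\ge0}\Big(1-\frac w{w_j}\Big)\prod_{t_j<0}\Big(1-\frac{w_j}w\Big).
\end{equation}
Indeed, the products converge and obey the same growth bound as $\phi$. The quotient of $\phi$ by them has the form $w^ke^{h(w)}$, with $h$ holomorphic on $\CC\setminus\{0\}$. The mean of $|\re h|$ over $|w|=e^{\pm t}$ is $O(t^2)$, so $h$ is constant.

On the circle $|w|=e^{\pm t}$, the logarithm of the modulus of the $j$-th factor exceeds its mean by at most $\log(1+e^{-|\pm t-t_j|})$. The zeros with $|t_j|>2t$ contribute at most $\sum_je^{-|t_j|/2}<\infty$. Thus $L_\phi(t)\le J_\phi(t)+2\nu(2t)+C$. Since $L_f\ge J_f=J_\phi+2\log c$, we get
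\begin{equation}\label{upper}
L_\phi(t)-L_f(t)\le2\nu(2t)+C .
\end{equation}

For a lower bound, let $p^\pm$ be the probability distributions on $\Z$ proportional to $|f_n|^2e^{\pm2nt}$, and let $\bar n_\pm$ be their means. Then $L_f'(t)=\bar n_+-\bar n_-$. Since $|\phi_n|=e^{y(n+\beta)^2}|f_n|$, Jensen's inequality gives
\begin{equation}\label{lower}
L_\phi(t)-L_f(t)=\frac12\sum_\pm\log\sum_np_n^\pm e^{2y(n+\beta)^2}\ge y\sum_\pm(\bar n_\pm+\beta)^2\ge\frac y2L_f'(t)^2 .
\end{equation}
As $L_f$ is convex,
\[
tL_f'(t)\ge L_f(t)-L_f(0)\ge J_f(t)-C\ge\frac t2\,\nu(t/2)-C .
\]
With \eqref{upper} and \eqref{lower}, this yields $\nu(t)^2\le C(1+\nu(4t))$ for $t\ge1$. If $\nu$ were unbounded, we would have $\nu(4t)\ge16\nu(t)$ for all large $t$, which contradicts $\nu(t)=O(t)$. So the products in \eqref{product} are finite. \qed

\section{Some auxiliary lemmas}

In the first lemma, $A\ge1$, and $U$, $\cQ$ and $q$ are as in Section 3.

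\begin{lemma}\label{compact}
Let $z_n\in\CC_+$ tend to $\tau\in\R$, and put $h_n=z_n-\tau$ and $y_n=\im z_n$. Let $(u_n)$ be a bounded sequence with
\[
\|u_n\|^2-\|U(z_n)u_n\|^2\le2Cy_n .
\]
Then, along a subsequence, $u_n$ converges in norm to some $u\in\cQ$ with $q(u)\le C$, and
\[
\Big\langle\frac{e^{ih_nA}-1}{ih_n}u_n,w\Big\rangle\longrightarrow q(u,w)\qquad\text{for all }w\in\cQ .
\]
\end{lemma}

\begin{proof}
The functions $k_n(t)=(1-e^{-2y_nt})/(2y_n)$ are increasing on $[0,\infty)$, satisfy $k_n(t)\le t$, and tend to $t$ locally uniformly. The hypothesis says that $\langle k_n(A)u_n,u_n\rangle\le C$. Hence $\limsup_n\|\one_{A>L}u_n\|^2\le C/L$ for every $L$. Since $\one_{A\le L}$ has finite rank, a subsequence converges in norm to some $u$. Moreover $q(\one_{A\le L}u)\le C$ for every $L$, so $q(u)\le C$.

For the last assertion, note that
\[
\Big|\frac{e^{ih_nt}-1}{ih_n}\Big|\le\int_0^te^{-y_n\sigma}\,d\sigma\le2k_n(t).
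\]
By the Cauchy--Schwarz inequality, the part of the scalar product where $A>L$ is at most $2\sqrt C\,\|\one_{A>L}A^{1/2}w\|$, uniformly in $n$. This tends to zero as $L\to\infty$. The part where $A\le L$ converges to $q(\one_{A\le L}u,w)$.
\end{proof}

\begin{lemma}\label{mehler}
Let $H$ be as in Theorem \ref{general}. Every $f\in\cA(H)$ extends to an entire function on $\CC^d$ with $|f(\zeta)|\le Ce^{C|\zeta|^2}$.
\end{lemma}

\begin{proof}
Write $f=e^{-cH}g$ with $g\in L^2$ and $c>0$. By Mehler's formula, the kernel of $e^{-cH}$ is a constant times $e^{-p(x,x')}$, where $p$ is a positive definite quadratic form on $\R^{2d}$. For $\zeta\in\CC^d$ and $x'\in\R^d$ we have $|e^{-p(\zeta,x')}|\le e^{C|\zeta|^2-c'|x'|^2}$, with $c'>0$. The claim follows from the Cauchy--Schwarz inequality.
\end{proof}

The last lemma is the classical uniqueness theorem of Luzin and Privalov, see \cite[Chapter X]{Gol}.

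\begin{lemma}\label{privalov}
Let $\Omega$ be a Jordan domain with rectifiable boundary. If a holomorphic function on $\Omega$ has nontangential limit zero on a subset of $\partial\Omega$ of positive length, then it vanishes identically.
\end{lemma}

\end{document}
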